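\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\sD}{\mathsf D}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Continuous blow-up for wave maps]{Continuous blow-up for wave maps
and the H\"older exponent $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge3$, the scale-invariant norm $L^{1/\alpha}_tC^\alpha$
controls the regularity of wave maps on $\R^{n+1}$ into all compact targets
if and only if $\alpha\ge1/2$. Below this exponent we construct smooth, nearly
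flat tori for which wave maps with arbitrarily small image blow up while
remaining continuous. The singular solutions can be made H\"older continuous,
with an exponent that tends to $1/2$ as $n\to\infty$.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold. Points of Minkowski space
$\R^{n+1}$ are written $x=(x^0,\dots,x^n)=(t,\vec x)$, with $r=|\vec x|$, and
$\partial$ is the spacetime gradient. A dot denotes the Minkowski product, of
signature $(-,+,\dots,+)$, and we use it to identify vectors with covectors.
A wave map is a critical point of
\begin{equation}\label{action}
\int g_{ij}(\phi)\,\partial\phi^i\cdot\partial\phi^j\,dx .
\end{equation}
We call a wave map on $[0,T)\times\R^n$ \emph{classical} if it is smooth and
is constant outside a bounded set. Such a map extends smoothly past $T$ if
$\partial\phi$ stays bounded; see \cite{ssbook} for the local theory. We ask
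how much less than this is enough.

Tao \cite{tao1d} showed that the one-dimensional problem is ill-posed in the
critical space $\dot H^{1/2}$, and traced the failure to the expression
$D^{-1}(f\,Dg)$. For $n\ge2$, on the other hand, smallness in $\dot H^{n/2}$
implies global regularity \cite{tao1,tao2,ss,tataru}. For large data and
$n=2$, a singularity can only form by concentrating a harmonic sphere
\cite{st}, and this does happen \cite{rs,colbrook}. For $n\ge3$ there are
self-similar singularities \cite{shatah,cst,dg,dm,wei}, and for $n\ge7$ there
are faster ones \cite{gin}. In all of these examples a profile of fixed size
shrinks to a point, so that the map becomes discontinuous. Harmonic maps are
smooth as soon as they are continuous, or take values in a small ball
\cite{hkw}. It is therefore natural to ask whether continuity, or a small
image, also protects a wave map from blow-up.

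The answer depends on the modulus of continuity. For $0<\alpha\le1$ put
$$[\phi]_\alpha(t)=\sup\Big\{\frac{\operatorname{dist}(\phi(x),\phi(x'))}
{|x-x'|^\alpha}:\ x\ne x'\in[0,t]\times\R^n\Big\},$$
and consider the scale-invariant condition
\begin{equation}\label{serrin}
\int_0^T[\phi]_\alpha(t)^{1/\alpha}\,dt<\infty .
\end{equation}
It becomes weaker as $\alpha$ decreases. For $\alpha=1/2$ it has the same
scaling as the norm $\|\partial\phi\|_{L^2_tL^{2n}_x}$ used in \cite{ss}.

\begin{theorem}\label{reg}
Let $n\ge1$ and $1/2\le\alpha\le1$. A classical wave map on
$[0,T)\times\R^n$ that obeys \eqref{serrin} extends smoothly past $T$.
\end{theorem}

Our main result is that this fails for every smaller exponent.

\begin{theorem}\label{main}
Let $n\ge3$ and $0<\alpha<1/2$. There is a torus with smooth metrics $g$,
arbitrarily close in $C^\infty$ to a flat metric, each of which has the
following property. For every $\delta>0$ there is a classical wave map $\phi$
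on some $[0,T)\times\R^n$ such that
\begin{itemize}
\item[(i)] $|\partial\phi(t,0)|\to\infty$ as $t\to T$;
\item[(ii)] $\phi$ extends continuously to $[0,T]\times\R^n$, and its image
lies in a ball of radius $\delta$;
\item[(iii)] the integral in \eqref{serrin} is at most $\delta$.
\end{itemize}
Moreover there is $\alpha_n>\frac{n-3}{2(n-1)}$ such that, if
$\alpha<\alpha_n$, we can also arrange
\begin{itemize}
\item[(iv)] $\sup_{t<T}[\phi]_\alpha(t)\le\delta$.
\end{itemize}
\end{theorem}

Note that $\alpha_3>0$, and that the lower bound for $\alpha_n$ tends to $1/2$.
Combining the two theorems gives

\begin{corollary}
For each $n\ge3$, condition \eqref{serrin} is a continuation criterion for all
closed targets if and only if $\alpha\ge1/2$. A bound in
$C^\alpha([0,T)\times\R^n)$ is a continuation criterion for all closed targets
and all dimensions if and only if $\alpha\ge1/2$. In no dimension $n\ge3$ does
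H\"older continuity of unspecified exponent, or smallness of the image,
prevent blow-up.
\end{corollary}

Our singular solution is a superposition of small waves. At distance $\rho$
from the singularity their amplitude is $a$ and their frequency is $\lambda$,
with $a\to0$ and $\lambda\rho\to\infty$. They exchange energy through
four-wave resonances, whose strength is $a^2\lambda\rho$. This quantity is the
source of the exponent $1/2$.

The target is built to fit the solution. We take this strategy from Tao's
examples for defocusing systems \cite{taonlw,taonls}; self-similar wave maps
have been obtained in a similar spirit in \cite{dg,wei}. In those works the
solution stays away from any single point of the target as it concentrates. The
new difficulty is that our solution converges to one point, where the metric
must still be smooth. Resonant rectangles are used as in \cite{ckstt}, and the
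device of adding one frequency at a time comes from discrete velocity models
\cite{bc}. Adjoining variables to make a system polynomial is an old idea
\cite{shannon}. The proof of Theorem \ref{reg} is a commutator estimate in the
style of \cite{cet}, with the one-sided kernels of \cite{rychkov}.

We now reduce Theorem \ref{main} to a local statement, which is proved in
Sections \ref{quart}--\ref{metric}.

\begin{proposition}\label{local}
For each $n\ge3$ there are $\beta\in(n-1,n)$ and $\mu>0$ with the following
property. Let $\nu,\eps>0$ satisfy
\begin{equation}\label{range}
\nu+\eps<1,\qquad 2\nu+\eps<\beta/2-1 .
\end{equation}
Put $\kappa=\beta-1-\nu-\eps$, $\rho=(\mu^2t^2+r^2)^{1/2}$, and
$$\lambda=\rho^{-\kappa},\qquad a=\rho^{\kappa-\beta/2},\qquad b=\rho^\nu,
\qquad N=\rho^{-\eps}.$$
Then there are a smooth metric $g$ near $0\in\R^m$, Euclidean at $0$, and a
smooth wave map $\phi=(Y,Z)$ on $\{t\le0,\ 0<\rho\le\rho_0\}$, for some $m$ and
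$\rho_0>0$, such that
\begin{equation}\label{sizes}
|Y|\lesssim b,\qquad|\partial Y|\lesssim bN/\rho,\qquad|Z|\lesssim a,\qquad
|\partial Z|\sim a\lambda=\rho^{-\beta/2}.
\end{equation}
\end{proposition}

For $\rho\le1$ these parameters satisfy
\begin{equation}\label{balance}
a^2\lambda b=N/\rho,\qquad a\le b,\qquad N/\rho\le\lambda .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
Replace $g(\zeta)$ by $g(\eta\zeta)$ and $\phi$ by $\phi/\eta$, with $\eta$
small. Interpolate to the Euclidean metric on $1/2\le|\zeta|\le1$, and pass to
$\R^m/3\Z^m$. This gives a metric on a torus which tends to the flat one in
$C^\infty$ as $\eta\to0$. Fix $\eta$, and decrease $\rho_0$ so that $\phi$ is
still a wave map.

Let $R$ be small, and let $\chi(\vec x)$ be a standard cutoff, equal to $1$ for
$r\le R$ and to $0$ for $r\ge2R$. Consider the Cauchy data of $\chi\phi$ at
time $-\tau$. On $r\ge R/4$ they are bounded in every $C^k$ as $\tau\to0$. By
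local existence and finite speed of propagation, for small $\tau$ they give a
classical wave map on $[-\tau,0)\times\R^n$. It equals $\phi$ for $r\le3R/4$,
and differs from $\chi\phi$ by $O_R(\tau)$ in $C^1$. So (i) and (ii) hold after
a time translation, and it remains to estimate $\chi\phi$.

By \eqref{sizes} and a dyadic partition of unity in $\rho$,
\begin{equation}\label{holder}
[\chi\phi]_\alpha(t)\lesssim\sum_{|t|\lesssim\rho\lesssim R}
\big(\rho^{(1-\alpha)\kappa-\beta/2}+\rho^{\nu-\alpha(1+\eps)}\big),
\end{equation}
where $\rho$ runs over powers of two. First take $\nu=\eps$. The second exponent
exceeds $-\alpha$. As $\eps\to0$ the first tends to
$-\alpha+(\frac12-\alpha)(\beta-2)$, so it also exceeds $-\alpha$ for small
$\eps$. Hence \eqref{holder} is $O(|t|^{c-\alpha})$ for some $c>0$, and (iii)
holds for small $\tau$.

Next, the function $2(1-\alpha^2)/(1-2\alpha)$ increases from $2$ to $\infty$
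on $[0,1/2)$, and is at most $n-1$ at $\frac{n-3}{2(n-1)}$. Let $\alpha_n$ be
the point where it equals $\beta$. If $\alpha<\alpha_n$, take $\nu=\alpha+\eps$
instead. Since
$$\frac\beta2-1>\frac{2\alpha-\alpha^2}{1-2\alpha}>2\alpha,$$
\eqref{range} holds for small $\eps$. The second exponent in \eqref{holder} is
positive, and the first tends to $\beta(\frac12-\alpha)-(1-\alpha^2)>0$. Thus
\eqref{holder} is $O(R^c)$ for some $c>0$, which gives (iv) and also (iii).
\end{proof}

\section{The continuation criterion}

Here we prove Theorem \ref{reg}; the notation of this section is not used
later. As $M$ is bounded,
$[\phi]_{1/2}\lesssim[\phi]_\alpha^{1/(2\alpha)}$. So we may assume that
$H(t)=1+[\phi]_{1/2}(t)$ lies in $L^2(0,T)$. Embed $M$ isometrically in a
Euclidean space, with $\phi=0$ outside a bounded set. Extend $\phi$ smoothly to
negative times, with bounded support. If $\Pi(p)$ is the orthogonal projection
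onto $T_pM$, then for $t\ge0$
\begin{equation}\label{ext}
\phi_t=\Pi(\phi)\phi_t,\qquad \Box\phi=B(\phi)(\partial\phi,\partial\phi),
\end{equation}
where $B$ is smooth and $\Pi B=0$ on $M$. Extend $\Pi$ and $B$ smoothly off $M$.

Let $s=n+2$ and $L=s+1$. Choose $K\in C_0^\infty(\{0<t<1\})$ with integral one
and with vanishing moments of orders $1,\dots,L$. Put
$K_j=2^{(n+1)j}K(2^j\,\cdot)$ and $\Delta_jf=(K_j-K_{j-1})*f$. These
convolutions involve only earlier times. Write
$\|f\|=\sup_{t'\le t}\|f(t')\|_{L^2}$. Taylor's formula gives
\begin{equation}\label{taylor}
\|\Delta_jf\|\lesssim2^{-jk}\|\partial^kf\|,\qquad0\le k\le L .
\end{equation}
We shall bound
$$X(t)=1+\sup_{j\ge1}2^{j(s-1)}\|\partial\Delta_j\phi\|,$$
which is finite for $t<T$.

Put $\phi_{\le l}=K_l*K_l*\phi$ and $\phi_0=\phi_{\le0}$, and for $l\ge1$ put
$$\phi_l=\phi_{\le l}-\phi_{\le l-1}=(K_l+K_{l-1})*\Delta_l\phi .$$
Then
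\begin{equation}\label{pieces}
\|\partial^k\phi_l\|\lesssim2^{l(k-s)}X\quad(k\ge0),\qquad
|\partial^k\phi_{\le l}|\lesssim2^{lk}\min(1,H2^{-l/2})\quad(k\ge1).
\end{equation}
Only the first bound with $k=0$ and $l\ge1$ needs comment. The kernel
$K_l*K_l-K_{l-1}*K_{l-1}$ also obeys \eqref{taylor}. Apply it to
$\phi=\sum_j\phi_j$, using one derivative for $j\ge l$ and $L$ derivatives for
$j<l$.

\begin{lemma}
Let $d\in\{1,2\}$ and $G=F(\phi)(\partial\phi)^{\otimes d}$, with $F$ smooth.
Let $\Pi'$ be a bounded matrix function with $\Pi'F=0$ on $M$. Then, for
$t\ge0$,
$$\|\Delta_jG(t)\|_{L^2}\lesssim H^{d-1}2^{j(\frac{d+1}2-s)}X,\qquad
\|\Pi'(\phi)\Delta_jG(t)\|_{L^2}\lesssim H^d2^{j(\frac d2-s)}X .$$
\end{lemma}

\begin{proof}
Write $G$ as the telescoping sum associated with
$F(\phi_{\le l})(\partial\phi_{\le l})^{\otimes d}$. The term $l=0$ contributes
$O(2^{-jL})$. The $l$-th increment is $G_l+F(\phi_{\le l})W_l$, where
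$$G_l=\big(F(\phi_{\le l})-F(\phi_{\le l-1})\big)
(\partial\phi_{\le l-1})^{\otimes d},\qquad
W_l=(\partial\phi_{\le l})^{\otimes d}-(\partial\phi_{\le l-1})^{\otimes d}.$$
By \eqref{pieces},
$$\|\partial^kG_l\|\lesssim2^{l(k+d-s)}\min(1,H2^{-l/2})^dX,\qquad
\|\partial^kW_l\|\lesssim2^{lk}H^{d-1}2^{l(\frac{d+1}2-s)}X .$$
Use \eqref{taylor} with $k=0$ for $l\ge j$ and with $k=L$ for $l<j$, and sum in
$l$. This proves the first estimate, and the second for the terms $G_l$.

For the remaining terms, at a point $x$ we have
$$\Pi'(\phi(x))\,\Delta_j\big[F(\phi_{\le l})W_l\big](x)
=\Pi'(\phi(x))\,\Delta_j\big[\big(F(\phi_{\le l})-F(\phi(x))\big)W_l\big](x).$$
At earlier points within $O(2^{-j})$ of $x$, the difference in parentheses is
$O(H2^{-\min(j,l)/2})$. Its derivatives of order $k\ge1$ are
$O(H2^{-l/2}2^{lk})$. So the same argument, with Minkowski's inequality applied
to the Taylor remainder, gains the factor $H2^{-\min(j,l)/2}$. Summing in $l$
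gives the second estimate.
\end{proof}

Let $t\ge T/2$, and let $j$ be so large that $\Delta_j$ involves only
nonnegative times. Then
$$-\frac12\frac d{dt}\|\partial\Delta_j\phi(t)\|_{L^2}^2
=\langle\Delta_j\phi_t,\Pi(\phi)\Delta_j\Box\phi\rangle
+\langle(1-\Pi(\phi))\Delta_j\phi_t,\Delta_j\Box\phi\rangle .$$
By the lemma, applied to the two identities \eqref{ext}, both terms are
$O(H^22^{2j(1-s)}X^2)$. The remaining values of $j$ and $t$ contribute a
bounded amount to $X$, since $\phi$ is bounded and has bounded support. Thus
$X(t)^2\lesssim1+\int_0^tH^2X^2$, and $X$ is bounded by Gronwall's inequality.
By \eqref{pieces} and Sobolev embedding, $\partial\phi$ is bounded. This proves
Theorem \ref{reg}. \qed

\section{Resonant quartets}\label{quart}

From now on $n\ge3$. We need a family of null frequencies in which waves can be
created and removed one at a time, and which has no unexpected conservation
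laws.

A \emph{quartet} is a tuple $q=(k_1,k_2,k_3,k_4)$ of distinct future null
vectors with
$$k_1+k_2=k_3+k_4,\qquad k_1\cdot k_2\ne0 .$$
Since $k_3\cdot k_4=k_1\cdot k_2$, any member can be moved to the last
position. Put $\sigma_q(k)=-1$ for $k=k_1,k_2$, put $\sigma_q(k)=1$ for
$k=k_3,k_4$, and put $\sigma_q(k)=0$ otherwise. To \emph{extend} a set is to add
a vector that forms a quartet with three of its elements. A set
\emph{generates} all the vectors obtained from it by finitely many extensions.
A real function $F$ on a set is \emph{additive} if $\sum_k\sigma_q(k)F(k)=0$ for
every quartet in the set.

Let $\cO=\Z[\sqrt2]$, and let $*$ be the conjugation $\sqrt2\mapsto-\sqrt2$,
applied to vectors coordinatewise. Put $\omega=1+\sqrt2$ and
$\Lambda=\omega^2=3+2\sqrt2$, so that $\omega\omega^*=-1$ and
$\Lambda^*=\Lambda^{-1}$. We use null coordinates $k=(u,v,p)$, where
$u=k^0+k^1$, $v=k^0-k^1$ and $p\in\R^{n-1}$. Define
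$$\cP_j=\{(\Lambda^j,\Lambda^{-j}|p|^2,p):p\in\cO^{n-1}\}=\Lambda^j\cP_0,$$
and let $\cP_j'$ be the same set with $u$ and $v$ exchanged. Let $\cN$ be the
set generated by $\cP_0\cup\cP_0'$. The functions $c+\xi\cdot k+\xi'\cdot k^*$
are additive on $\cN$. We call them \emph{standard}.

\begin{lemma}\label{arith}
The set $\cN$ is generated by a finite subset, and $\Lambda\cN=\cN$. Every
additive function on $\cN$ is standard.
\end{lemma}

\begin{proof}
We identify $\cP_0$ with $\cO^{n-1}$, with coordinate vectors $e_l$. Its
quartets are exactly the rectangles. Let the height of $i+j\sqrt2$ be
$\max(|i|,|j|)$. We claim that the points with coordinates of height at most
one generate $\cP_0$. Suppose that height $h\ge1$ has been reached, and let $c$
have height $h+1$. By halving, write $c=c_1+c_2$, where $c_1,c_2\ne0$ and
$c_1,c_2,c_1-c_2$ have height at most $h$. For $l'\ne l$, the rectangle with
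vertices $0$, $c_1(e_l+e_{l'})$ and $c_2(e_l-e_{l'})$ produces
$ce_l+(c_1-c_2)e_{l'}$. If $c_1\ne c_2$, a second rectangle, with the vertices
$(c_1-c_2)e_{l'}$ and $0$, produces $ce_l$. Sums of orthogonal vectors then give
all points of height $h+1$. The same argument applies to $\cP_0'$, so $\cN$ is
finitely generated.

Next let $j\ne0$, and let $k,k'\in\cP_j$ lie over $p$ and $p+ce_l$, where
$c\in\cO\setminus\{0\}$. Then
$$k'-k=(0,\ \Lambda^{-j}c(2p_l+c),\ ce_l).$$
As $\Lambda^{-j}\equiv1$ modulo $2\cO$, we have $\Lambda^{-j}(2p_l+c)=2c'+c$ for
some $c'\in\cO$. So $k'-k$ is also the difference of the points of $\cP_0$ over
$(c'+c)e_l$ and $c'e_l$. This difference is spacelike, so the four vectors are
not all parallel, and they form a quartet. Thus $\cP_0$ and any one point of
$\cP_j$ generate $\cP_j$. Since
\begin{equation}\label{meet}
(\Lambda^j,1,\pm\omega^je_l)\in\cP_j\cap\cP_0',
\end{equation}
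we get $\cP_j\subset\cN$. By symmetry $\cP_j'\subset\cN$, and therefore
$\Lambda\cN=\cN$.

Finally let $F$ be additive. On $\cP_0$ we may assume that $F(0)=0$, and then
$F(p)=\sum_lf_l(p_l)$. The squares with vertices $\pm ce_l,\pm ce_{l'}$ show
that all the $f_l$ have the same even part $f$. Averaging over the two
rectangles spanned by $c_1(e_l\pm e_{l'})$ and $c_2(e_l\mp e_{l'})$ gives
$$f_l(c_1+c_2)+f(c_1-c_2)=f_l(c_1)+f_l(c_2)+f(c_1)+f(c_2).$$
So the odd part of $f_l$ is a homomorphism, and $f$ is a quadratic form on
$\cO\cong\Z^2$. The former is a combination of $c$ and $c^*$, and the latter is
a combination of $c^2$, $c^{*2}$ and $cc^*$. Hence on $\cP_0$ the function $F$
is a standard function plus a multiple of $\langle p,p^*\rangle$. The multiple
is zero, because $\langle p,p^*\rangle$ fails to be additive, by $8$, on the
rectangle spanned by $\omega e_1+e_2$ and $\omega^*e_1+e_2$.

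Thus $F$ is standard on $\cP_0$, and likewise on $\cP_0'$. Subtract a standard
function so that $F=0$ on $\cP_0$. By the quartets of the previous step, $F$ is
then constant on each $\cP_j$. On $\cP_0'$ we have $F=c+F_1(u)+F_2(p)$, with
homomorphisms $F_1,F_2$. By \eqref{meet}, $F_2(\omega^je_l)=0$ for $j=0,1$, so
$F_2=0$. Taking $j=0$ in \eqref{meet} also gives $c+F_1(1)=0$. So $F$ agrees
with the standard function $c+F_1(u)$ on $\cP_0\cup\cP_0'$, and hence on $\cN$.
\end{proof}

Call a finite subset of $\cN$ \emph{complete} if all its additive functions are
standard. An extension of a complete set is complete.

\begin{lemma}\label{chain}
For every finite $S\subset\cN$ there are an integer $\ell\ge1$ and complete sets
$S_i$, $i\in\Z$, with the following properties. We have
$S_{i+\ell}=\Lambda S_i$ for all $i$, and $S\subset S_i$ for $0\le i\le\ell$. Of
any two consecutive sets, one is an extension of the other.
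\end{lemma}

\begin{proof}
Exhaust $\cN$ by successive extensions of a finite generating set. Restriction
of additive functions from each set to the previous one is injective, so it is
eventually bijective. From then on every additive function extends to $\cN$,
and the sets are complete by Lemma \ref{arith}. Choose such a set $C$
containing $S\cup\Lambda^{-1}S$.

Both $C$ and $\Lambda C$ generate $\cN$. Extend $C$ repeatedly to a set
containing $\Lambda C$, and then extend $\Lambda C$ repeatedly to a set $U$
containing that one. Then $U$ can be reached by extensions from $C$ as well as
from $\Lambda C$. Let $S_0,\dots,S_\ell$ run from $C$ up to $U$ and down to
$\Lambda C$, and continue by scaling.
\end{proof}

\section{The amplitudes}

Our solution will contain waves $A_ke^{ik\cdot x}$, with $k\in\cN$. The standard
functions give three conservation laws for the $A_k$, which we solve first.
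Put
$$\mathbf m(k)=(k\otimes k,\ k,\ k\otimes k^*)\in W_1\times W_2\times W_3 .$$
Here $W_1$ is the space of symmetric tensors with zero Minkowski trace,
$W_2=\R^{n+1}$, and $W_3$ is the space of all $2$-tensors. Let $\cK$ be the
convex cone generated by $\mathbf m(\cN)$, and let $\cK_i\subset W_i$ be its
projections. Let $\mathbf t=(1,\vec0)$.

\begin{lemma}\label{cones}
The interiors of $\cK_1$, $\cK_2$, $\cK_3$ contain, respectively, the positive
definite elements of $W_1$, the future timelike vectors, and
$\mathbf t\otimes\mathbf t$. If $V_i\subset\operatorname{int}\cK_i$ are
compact, there are constants $c_i>0$ with
$c_1V_1\times c_2V_2\times c_3V_3\subset\operatorname{int}\cK$.
\end{lemma}

\begin{proof}
The directions of $\cP_0$ are dense in the future null cone. This settles
$\cK_2$. Write a positive element of $W_1$ as $\sum\xi_j\otimes\xi_j$. If some
$\xi_j$ is not null, then one is timelike and another is spacelike, and we can
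rotate this pair until one of them is null. By induction all the $\xi_j$ can be
made null. This settles $\cK_1$.

If $\mathbf t\otimes\mathbf t$ were not interior to $\cK_3$, there would be a
bilinear form $B\ne0$ with $B(k,k^*)\ge0$ on $\cN$ and
$B(\mathbf t,\mathbf t)\le0$. For $k\in\cP_0$, average $k\otimes k^*$ over the
spatial coordinate reflections and the permutations of $p$. The result lies in
$\cK_3$. It is diagonal, with entries $k^0k^{*0}>0$, $k^1k^{*1}$, and
$\langle p,p^*\rangle/(n-1)$ repeated. For $p=0$, $\omega e_1$, $\omega^2e_1$
the last two entries have signs $(+,0)$, $(-,-)$, $(-,+)$. So the spatial part
of any such average can be cancelled by a nonnegative combination of these
three, leaving a positive multiple of $\mathbf t\otimes\mathbf t$. It follows
that $B(k,k^*)=0$ on $\cP_0$. But $(p,p^*)$ runs over a full lattice in
$\R^{n-1}\times\R^{n-1}$, so this polynomial identity holds with $p$ and $p^*$
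independent. Hence $B=0$, a contradiction.

For the last claim, choose a finite $S\subset\cN$ such that each $V_i$ is
interior to the cone generated by the $i$-th components of $\mathbf m(S)$.
Replacing $k$ by $\Lambda k$ multiplies the components by
$(\Lambda^2,\Lambda,1)$. Take
$(c_1,c_2,c_3)=(\Lambda^{2h},\Lambda^h,\Lambda^{2h})$, and divide the components
by these numbers. For $\Lambda^{2h}S$, $S$ and $\Lambda^{-2h}S$ the resulting
multipliers are proportional to
$$(1,\Lambda^{-h},\Lambda^{-4h}),\qquad(\Lambda^{-h},1,\Lambda^{-h}),\qquad
(\Lambda^{-4h},\Lambda^{-h},1).$$
As $h\to\infty$ these converge to the coordinate vectors, and the claim follows
for large $h$.
\end{proof}

\begin{lemma}\label{fields}
There are $\mu>0$ and $\beta\in(n-1,n)$ such that the following holds whenever
\eqref{range} does. There is a map
$\mathbf M=(\mathbf M_1,\mathbf M_2,\mathbf M_3)$ from $\{t\le0,\ \rho>0\}$ to
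$W_1\times W_2\times W_3$ whose components are divergence-free in the first
index. They equal $a^2\lambda^2$, $a^2\lambda$ and $a^2$, respectively, times
polynomials in $x/\rho$. Moreover $\mathbf M\in\operatorname{int}\cK$ where
$\Lambda^{-1}\le\lambda\le\Lambda^2$.
\end{lemma}

\begin{proof}
Let $\mathsf R=r\partial_r$ and $\theta=r^2/\rho^2\in[0,1]$. Then
$\mathsf R\rho=\theta\rho$ and $\mathsf R\theta=2\theta(1-\theta)$. The vector
field
$$J_\gamma=\big((\mathsf R+n)\rho^\gamma,\ -\vec x\,\partial_t\rho^\gamma\big)$$
is divergence-free. For $-2\le\gamma\le n$ its time component is at least
$\rho^\gamma$, and its spatial part is $O(\mu\rho^\gamma)$. By Lemma
\ref{cones}, for small $\mu$ we have $J_\gamma\in\operatorname{int}\cK_2$ and
$J_\gamma\otimes\mathbf t\in\operatorname{int}\cK_3$ for all such $\gamma$.

Next put $\psi=\rho^{-\beta}$ and
$\Phi=(\mathsf R+n+2)\psi=(n+2-\beta\theta)\psi$, and
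$$E=(\mathsf R+n)\Phi,\qquad P=\Phi+r^2\psi_{tt},\qquad Q=(E-P)/(n-1).$$
Define a trace-free symmetric tensor by
$$T^{00}=E,\qquad T^{0i}=-x^i\Phi_t,\qquad
T^{ij}=Q\delta^{ij}+(P-Q)x^ix^j/r^2 .$$
Since $(n-1)(P-Q)=nr^2\psi_{tt}-\mathsf R\Phi$ is divisible by $\theta$, the
tensor $T$ is $\psi$ times a polynomial in $x/\rho$. The time component of its
divergence vanishes by the definition of $E$. The radial component vanishes
because $(\mathsf R+n)P=E+r^2\Phi_{tt}$.

We compute
$r^2\psi_{tt}=\beta\mu^2\theta\,[(\beta+2)(1-\theta)-1]\,\psi$. For
$\beta=n-1$ this gives $P\ge(3-O(\mu^2))\psi$ and $T^{0i}=O(\mu\psi)$, and
\begin{align*}
E-P&=\beta(1-\theta)\big(n+2-(n+1)\theta\big)\psi-r^2\psi_{tt}\\
&\ge\beta\big[(1-\theta)(1-(n+1)\mu^2)+\mu^2\theta\big]\psi .
\end{align*}
So $T$ is positive definite for small $\mu$. Fix such a $\mu$. By compactness,
$T$ remains positive definite for $\beta$ slightly larger than $n-1$. Fix such a
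$\beta$. We take
$$\mathbf M=(c_1T,\ c_2J_{\kappa-\beta},\ c_3J_{2\kappa-\beta}\otimes\mathbf t),$$
with the constants $c_i$ supplied by Lemma \ref{cones}.
\end{proof}

The compact set of values in Lemma \ref{fields} is interior to the cone
generated by $\mathbf m(S)$, for some finite $S\subset\cN$. Apply Lemma
\ref{chain} to $S$, and define
$$s=\ell\log\lambda/\log\Lambda .$$
For $0\le i<\ell$, on the compact set $\{t\le0,\ |s-i|\le1\}$, we can write
\begin{equation}\label{decomp}
\mathbf M=\sum_{k\in S_i}n^i_k\,\mathbf m(k),\qquad n^i_k>0 .
\end{equation}
Indeed, a continuous solution exists by convexity and a partition of unity.
Approximate it by polynomials in $x$, and correct the error with a fixed linear
right inverse. Extend \eqref{decomp} to all $i$ by requiring $n^i_k/a^2$ to be
invariant under
$(i,k,x)\mapsto(i+\ell,\Lambda k,\Lambda^{-1/\kappa}x)$. Then each $n^i_k/a^2$
is a polynomial in $x/\rho$ and in finitely many exponentials $e^{c(s-i)}$.

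The coefficients of the metric will have to be polynomial in the solution, up
to very small errors. The following definition is designed for this purpose.
Let $\Omega=\{t\le0,\ 0<\rho\le1\}$ and $\sD=(\rho/N)\partial$. A smooth
function on $\Omega$ is \emph{negligible} if it and all its derivatives are
$O(\rho^j)$ for every $j$. We write $\equiv$ for equality modulo negligible
functions. A function $f$ is \emph{elementary} if there are finitely many
bounded smooth functions $f_1,\dots,f_L$ such that $f$, and all the components
of all the $\sD f_l$, are polynomials in $f_1,\dots,f_L$ modulo negligible
functions.

Elementary functions form an algebra that is closed under $\sD$. Their
derivatives grow at most like powers of $1/\rho$. The algebra contains
$x^j/\rho$, $\rho^\eps$, $\cos cs$ and $\sin cs$. If it contains $f$ and
$\inf f>0$, then it contains $f^c$ for all real $c$, as we see by adjoining
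$f^{-1}$ and $f^c$.

Fix a large multiple $I$ of $\ell$. Conditions on $s$ will now be read modulo
$I$. Given $s_0$ and $0<h<1$, put
$$w=(1+e^{-N\varsigma})^{-1},\qquad
\varsigma=\cos\frac{2\pi(s-s_0)}I-\cos\frac{2\pi h}I .$$
Then $\sD w=w(1-w)\sD(N\varsigma)$, and $\sD(N\varsigma)$ is elementary. Let
$h'<h<h''$. After a negligible modification by smooth cutoffs in $s$, we have
$0\le w\le1$, with $w=1$ for $|s-s_0|\le h'$ and $w=0$ for $|s-s_0|\ge h''$. We
call such a function a \emph{window}. Windows are elementary, and
\begin{equation}\label{window}
\sD w\equiv w\times(\text{elementary}).
\end{equation}

Say that a function is \emph{elementary near $s_0$} if it agrees with an
elementary function wherever $s$ is close to $s_0$ modulo $I$. We record three
consequences of the existence of windows.
\begin{itemize}
\item Every open cover of $\R/I\Z$ has a subordinate elementary partition of
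unity. So a function that is elementary near every $s_0$ is elementary.
\item If $s'$ is the representative of $s$ near $s_0$, then $e^{cs'}$ is
elementary near $s_0$. Indeed $we^{cs'}$ is elementary, by \eqref{window}.
\item If $f$ is elementary and bounded below by a positive constant near $s_0$,
then $f^c$ is elementary near $s_0$. To see this, use $(wf+1-w)^c$.
\end{itemize}

Let $w_i$ be a window equal to $1$ for $|s-i|\le0.6$ and to $0$ for
$|s-i|\ge0.9$, and put $\chi_i=w_i^2/\sum_{j\in\Z/I\Z}w_j^2$. Define $A_k\ge0$
by
\begin{equation}\label{amp}
A_k^2=\sum_{i:\ k\in S_i,\ |s-i|<1}\chi_i\,n^i_k ,
\end{equation}
where, in this formula only, $|s-i|$ is the ordinary distance. By
\eqref{decomp},
\begin{equation}\label{moments}
\sum_kA_k^2\,\mathbf m(k)=\mathbf M .
\end{equation}

Consider all the vectors $k$ and all the quartets $q$ that lie in some $S_i$.
Identify those which differ by a power of $\Lambda^{I/\ell}$; this leaves
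finitely many classes. The vectors with $A_k\ne0$ near a given point have size
comparable to $\lambda$, and so do all the vectors that share a quartet with
them. The constants here do not depend on $I$. So if $I$ is large, these vectors
lie in distinct classes, and we use them locally as names for their classes.
With this convention $A_k$ and $A_ke^{ik\cdot x}$ are finitely many functions
on $\Omega$, and $k/\lambda$ is locally elementary. We write $A_{q\setminus k}$
for the product of the amplitudes of the three members of $q$ other than $k$.

\begin{lemma}\label{coeff}
There are functions $c_q$ and vector fields $\gamma_k,\upsilon_k,X_k$ on
$\Omega$ such that
\begin{equation}\label{list}
A_k/a,\qquad c_q/b,\qquad\rho\gamma_k/N,\qquad\rho\upsilon_k/N,\qquad
a^2\lambda X_k
\end{equation}
are elementary, and
\begin{align}
A_k\gamma_k&\equiv\partial A_k,\label{e1}\\
4k\cdot\partial A_k&=\sum_{q\ni k}\sigma_q(k)\,c_q\,(k_1\cdot k_2)\,
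A_{q\setminus k},\label{e2}\\
A_k\upsilon_k&=-\sum_{q:\,k_1=k}c_qA_{q\setminus k}\,k_2
-\sum_{q:\,k_2=k}c_qA_{q\setminus k}\,k_1,\label{e3}\\
\xi&=\sum_kA_k^2\,(X_k\cdot\xi)\,k\qquad\text{for all }\xi\in\R^{n+1}.
\label{e4}
\end{align}
Also $\max_kA_k\sim a$.
\end{lemma}

\begin{proof}
The equations are linear in the unknowns. By a partition of unity it is enough
to solve them near each $s_0$. Let $i$ be a nearest integer to $s_0$. For
$k\in S_i$, the function $A_k/a$ is elementary and bounded below near $s_0$. At
most one other window $w_{i'}$ is nonzero there, with $i'=i\pm1$. So at most one
other vector $\hat k$ is present, and $A_{\hat k}/a$ is $w_{i'}$ times a locally
elementary function that is bounded below. Thus \eqref{e1} can be solved, by
division for $k\in S_i$ and by \eqref{window} for $\hat k$. To solve \eqref{e4},
choose a basis of $\R^{n+1}$ in $S_i$ and use the dual basis.

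By \eqref{moments} and Lemma \ref{fields}, the numbers
$2k\cdot\partial(A_k^2)$ are orthogonal to every standard function of $k$. They
equal $\lambda a^2N/\rho$ times elementary functions. If $\hat k$ is present, it
is the last member of a quartet $\hat q=(k_1,k_2,k_3,\hat k)$ whose other
members lie in $S_i$. Put
$$c_{\hat q}=\frac{4\hat k\cdot\partial A_{\hat k}}
{(k_1\cdot k_2)A_{k_1}A_{k_2}A_{k_3}} .$$
This gives \eqref{e2} for $\hat k$. The function
$$k\mapsto2k\cdot\partial(A_k^2)-2\hat k\cdot\partial(A_{\hat k}^2)\,
\sigma_{\hat q}(k)$$
is supported on $S_i$, and is still orthogonal to the standard functions. Omit
the last term if $\hat k$ is absent. Since $S_i$ is complete, this function
equals $\sum_{q\subset S_i}Q_q\sigma_q$, where the $Q_q$ are fixed linear
functions of its values. For $q\subset S_i$ put
$$c_q=\frac{Q_q}{(k_1\cdot k_2)A_{k_1}A_{k_2}A_{k_3}A_{k_4}},$$
and let all other $c_q$ vanish. Then \eqref{e2} holds. Each $c_q$ is
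$N/(\rho a^2\lambda)=b$ times an elementary function, by \eqref{balance}.

Finally, $c_q\ne0$ only if $k_1,k_2\in S_i$. So \eqref{e3} is solved by
division, and $\upsilon_k$ is $ba^2\lambda=N/\rho$ times an elementary field.
\end{proof}

\section{The metric}\label{metric}

We now prove Proposition \ref{local}. Choose one finite list $f_1,\dots,f_L$,
as in the definition of elementary functions, that serves for all the functions
\eqref{list}. We may assume that it includes $\rho^\eps$ and the $x^j/\rho$. Let
$\mathcal U$ be the set of monomials of degree at most $d$ in the $f_l$, where
$d$ is large.

The target $\R^m$ has a real coordinate $y_u$ for each $u\in\mathcal U$, and a
complex coordinate $z_k$ for each class $k$. Our map is $\phi=(Y,Z)$, where
$$Y_u=b\,u,\qquad Z_k=A_ke^{ik\cdot x}.$$
The bounds \eqref{sizes} follow from Lemma \ref{coeff} and \eqref{balance}.

The form $\Im(\bar z_k\,dz_k)$ pulls back under $\phi$ to $A_k^2k$. So by
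\eqref{e4}, a field $\xi$ on $\Omega$ is the pull-back of
$$\sum_k(X_k\cdot\xi)\,\Im(\bar z_k\,dz_k),$$
provided the coefficients can be expressed as functions of $Y$. For
$\xi=\gamma_{k'}$ or $\upsilon_{k'}$, the coefficients are $b$ times polynomials
in the $f_l$, modulo negligible functions. So are the $c_q$. If $d$ is large,
all of these are therefore linear functions of $Y$, modulo negligible
functions. For $\xi=\partial Y_u$ the coefficients are
$$b^2\,(a^2\lambda X_k)\cdot(\sD u+\nu\rho^\eps u\,\partial\rho).$$
Modulo negligible functions this is $b^2$ times a polynomial in the $f_l$ of
degree at most $d+C$, where $C$ does not depend on $d$. If $d\ge C$, it is a
quadratic form in $Y$. This is the step that closes the construction: the
coordinates $y_u$ can be driven without introducing further coordinates.

We have obtained real polynomial $1$-forms $\Gamma_k,\Upsilon_k,\Theta_u$ and
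linear functions $C_q(y)$ on $\R^m$, all vanishing at the origin, with
$$\phi^*\Gamma_k\equiv\gamma_k,\qquad\phi^*\Upsilon_k\equiv\upsilon_k,\qquad
\phi^*\Theta_u\equiv dY_u,\qquad C_q(Y)\equiv c_q .$$
Put $Dz_k=dz_k-z_k\Gamma_k$, and define
\begin{align*}
g_0=\sum_u(dy_u-\Theta_u)^2
&+\sum_k\big(|Dz_k|^2+\Re(\bar z_kDz_k)\,\Upsilon_k\big)\\
&+\sum_qC_q(y)\,\Im\big(\bar z_{k_3}\bar z_{k_4}Dz_{k_1}Dz_{k_2}\big).
\end{align*}
This symmetric tensor is polynomial, and is Euclidean at the origin.

For any symmetric tensor $g$, write the first variation of \eqref{action} at
$\phi$ as $\int\langle\cE(g),\delta\phi\rangle$. The covector $\cE(g)$ is linear
in $g$, and $\phi$ is a wave map for a metric $g$ exactly when $\cE(g)=0$.

\begin{lemma}
$\cE(g_0)$ is negligible.
\end{lemma}

\begin{proof}
All derivatives of $\phi$ grow at most like powers of $1/\rho$, so we may
compute modulo negligible coefficients. The terms $(dy_u-\Theta_u)^2$ are
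squares of forms whose pull-backs vanish, so they do not contribute. Neither
does any other term all of whose variables $z_k$, apart from those inside
$\Gamma$ and $\Upsilon$, vanish identically near the point considered. In the
remaining terms we can use the local names of the classes.

By \eqref{e1}, $Dz_k$ pulls back to $ikA_ke^{ik\cdot x}$. Take a general
variation, and write $\delta z_k=(\xi_k+i\eta_k)e^{ik\cdot x}$, with $\xi_k$ and
$\eta_k$ real. Let $\dot\gamma_k$ be the resulting variation of
$\phi^*\Gamma_k$, and put
$$\varpi_k=\partial\xi_k-\gamma_k\xi_k-A_k\dot\gamma_k .$$
This field is real, and
$$e^{-ik\cdot x}\,\delta(Dz_k)=(\varpi_k-k\eta_k)
+i(\partial\eta_k-\gamma_k\eta_k+k\xi_k).$$
Since $k\cdot k=0$, the variation of $|Dz_k|^2$ is
$2k\cdot(A_k\partial\eta_k-\eta_k\partial A_k)$. After integration by parts this
becomes
$$-4\eta_k\,k\cdot\partial A_k .$$
The form $\Re(\bar z_kDz_k)$ pulls back to zero, and its variation is
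$A_k\varpi_k$. So the term containing $\Upsilon_k$ contributes
$$A_k\,\upsilon_k\cdot\varpi_k .$$
In a quartet the phases cancel, and
$\bar z_{k_3}\bar z_{k_4}Dz_{k_1}\cdot Dz_{k_2}$ is real along $\phi$. So the
variation of $C_q$ does not contribute, and the term belonging to $q$ gives
$$c_q\Big[(k_1\cdot k_2)\sum_{k\in q}\sigma_q(k)A_{q\setminus k}\,\eta_k
+A_{q\setminus k_1}\,k_2\cdot\varpi_{k_1}
+A_{q\setminus k_2}\,k_1\cdot\varpi_{k_2}\Big].$$
Adding up, the coefficient of $\eta_k$ vanishes by \eqref{e2}, and the
coefficient of $\varpi_k$ vanishes by \eqref{e3}.
\end{proof}

It remains to remove the negligible error. The coordinates $y$ determine the
spacetime point. Indeed, let $y_{\mathbf 1}$ be the coordinate belonging to the
monomial $1$, and on $\{y_{\mathbf 1}>0\}$ define
$$\pi^j=y_{x^j/\rho}\;y_{\mathbf 1}^{1/\nu-1}.$$
Then $\pi\circ\phi$ is the identity. As $a\le b$, the image of $\phi$ lies in a
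cone $|\zeta|\le Cy_{\mathbf 1}$, where $\zeta=(y,z)$. Let $\chi$ be a smooth
function of $\zeta/y_{\mathbf 1}$ that is supported in a larger cone of this
type, and equals $1$ near the smaller one.

A negligible function $f$ is smooth on $\overline\Omega$. Extend it smoothly to
$\R^{n+1}$; it vanishes to infinite order at the origin. On the support of
$\chi$ we have $|\pi|\lesssim y_{\mathbf 1}^{1/\nu}$, and the derivatives of
$\pi$ and $\chi$ grow at most like powers of $1/y_{\mathbf 1}$. Hence
$\chi\,f\circ\pi$, and its products with derivatives of $\pi$, are smooth near
$0\in\R^m$ and vanish there to infinite order.

We first correct the tangential part of the error. Let
$$g_1=\chi\,h_{ij}(\pi)\,d\pi^i\,d\pi^j,$$
where $h$ is symmetric and negligible. A variation
$\delta\phi=V^j\partial_j\phi$ changes $\pi\circ\phi$ by $V$. It follows that
$$\langle\cE(g_1),\partial_j\phi\rangle=-\partial^iH_{ij},$$
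where $H$ is $2h$ minus $\operatorname{tr}h$ times the Minkowski metric. Since
$n\ne1$, every symmetric $H$ arises in this way. We can solve
$$\partial^iH_{ij}=\langle\cE(g_0),\partial_j\phi\rangle$$
with $H$ diagonal, by integrating the $j$-th equation in $x^j$ from the
hyperplane $x^j=0$. The segment of integration stays in $\overline\Omega$, and
$\rho$ is largest at its endpoint $x$. So $H$ is negligible.

Now $F=\cE(g_0+g_1)$ is negligible, and $\langle F,\partial_j\phi\rangle=0$ for
all $j$. Extend $F$ and $\langle F,\phi\rangle$ as above, and put
$$U(\zeta)=\langle F(\pi(\zeta)),\zeta\rangle
-\langle F,\phi\rangle(\pi(\zeta)).$$
Along $\phi$ we have $U=0$ and
$$dU=F-\langle F,\partial_j\phi\rangle\,d\pi^j=F .$$
Let $g_2=-\chi\,U\,(d\pi^1)^2$. As $\partial x^1\cdot\partial x^1=1$, we get
$\cE(g_2)=-F$.

Therefore $g=g_0+g_1+g_2$ satisfies $\cE(g)=0$. It is smooth near the origin and
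Euclidean at the origin, so it is a Riemannian metric on a neighbourhood of the
origin. That neighbourhood contains the image of $\{\rho\le\rho_0\}$ if $\rho_0$
is small. This proves Proposition \ref{local}, and hence Theorem \ref{main}.
\qed

\section{Further Remarks}

The energy density of our solutions is comparable to $\rho^{-\beta}$. We need
$\beta>2$ in order to have $a\to0$, while finite energy requires $\beta<n$. This
is why the construction starts at $n=3$. The restriction cannot be removed. For
$n=1$ all classical wave maps are global \cite{ssbook}. For $n=2$ a map that is
continuous up to time $T$ cannot concentrate a harmonic sphere, so it is regular
by \cite{st}. Since $\beta<n$, the solutions of Theorem \ref{main} can be taken
to have arbitrarily small energy. Since $\beta>2$, their gradient grows faster
than the self-similar rate.

The expression $D^{-1}(f\,Dg)$ of \cite{tao1d} plays a visible role. The
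coordinates $Y_u$ are, up to negligible errors, integrals of the forms
$\Im(\bar Z_k\,dZ_k)$ with slowly varying coefficients. These forms have size
$a^2\lambda$, which a $C^\alpha$ bound controls only when $\alpha\ge1/2$. Below
that exponent a wave that is small in $C^\alpha$ can drive the coordinates
$Y_u$, which in turn switch the resonances on and off.

Several questions are left open. Our targets have large dimension and depend on
$n$ and $\alpha$. They are smooth, but the construction does not make them
analytic. We do not know whether the round sphere, or every non-flat target,
admits continuous blow-up, and we have proved nothing about stability. Finally,
although the threshold for \eqref{serrin} is exact in each dimension, the
threshold for a uniform $C^\alpha$ bound in a fixed dimension $n$ has only been
located between $\alpha_n$ and $1/2$.

\end{document}
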